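\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{ass}{AS\hspace*{-3pt}}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\L}{\mathbb{L}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Cov}{\mathrm{Cov}}

\begin{document}

\title{Berry-Esseen bound and Edgeworth expansion\\ for stationary mixing processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
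Consider a real process $(Y_t)_{t\in\T}$, in discrete or continuous time, with stationary centered increments and positive asymptotic variance. We establish
\begin{enumerate}[(a)]
\item the Berry-Esseen theorem with rate $t^{-1/2}$,
\item the first-order Edgeworth expansion, under a nonlattice condition,
\end{enumerate}
when the strong mixing coefficients of the increments satisfy $\sum_g g\int_0^{\alpha(g)}Q^3<\infty$, where $Q$ is the quantile function of $|Y_1|$. No Markov structure is required. For bounded increments the condition is $\sum_g g\,\alpha(g)<\infty$, and the logarithmic loss in Tikhomirov's bound disappears. Both results also hold if $\E[|Y_1|^3]<\infty$ and the $\rho$-mixing coefficients satisfy $\sum_g g\,\rho(g)^{2/3}<\infty$. In particular, for Markov additive processes with an $\L^2$-spectral gap, the moment of order $3+\varepsilon$ required by Ferr\'e, Herv\'e and Ledoux is reduced to the optimal order $3$.
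\end{abstract}

\section{Introduction}

This paper deals with the accuracy of the Gaussian approximation for processes with stationary and weakly dependent increments. Its starting point is the work of Ferr\'e, Herv\'e and Ledoux \cite{FHL} on Markov additive processes (MAPs) whose driving process has an $\L^2$-spectral gap. They deduce the central limit theorem (CLT) from the $\rho$-mixing of the increments. Their Berry-Esseen bound and Edgeworth expansion come instead from perturbation theory, at the price of a moment of order $3+\varepsilon$. We show that mixing alone yields these two refinements, and that it yields them at the order $3$.

For general stationary mixing sequences, the rate $n^{-1/2}$ in the Kolmogorov distance is an old problem. Tikhomirov \cite{Tik} obtained $n^{-1/2}\log^2n$ under exponential strong mixing. The rate $n^{-1/2}$ was reached by Bolthausen \cite{Bol} for strongly mixing Harris recurrent Markov chains, by Rio \cite{Rio96} for bounded $\phi$-mixing sequences, and by Jirak \cite{Jir16,Jir26} for functions of an independent sequence under coupling conditions. Dedecker and Rio \cite{DR} reached it under strong mixing, but in the Wasserstein distance $W_1$. Lahiri and Sun \cite{LS} record that in the Kolmogorov distance it is unknown even for an exponential strong mixing rate, and we know of no later solution.

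Let $\T$ be $\N$ or $[0,+\infty)$, and let $(Y_t)_{t\in\T}$ be a real process with $Y_0=0$. Set
\[
Y_{a,b}:=Y_b-Y_a,\qquad \xi_k:=Y_{k-1,k},\qquad \cF_a^b:=\sigma(Y_{a,s},\ a\le s\le b).
\]
For $g\in\N$, the mixing coefficients across a gap of length $g$ are
\begin{align*}
\alpha(g)&:=\sup\big\{|\P(A\cap B)-\P(A)\P(B)|:\ a\in\T,\ A\in\cF_0^a,\ B\in\cF_{a+g}^\infty\big\},\\
\rho(g)&:=\sup\big\{|\mathrm{Corr}(U,V)|:\ a\in\T,\ U\in\L^2(\cF_0^a),\ V\in\L^2(\cF_{a+g}^\infty)\big\}.
\end{align*}
Let $Q(u):=\inf\{x\ge0:\P(|Y_1|>x)\le u\}$. Our assumptions are the following.

\begin{ass}
The law of $(Y_{s,s+t})_{t\in\T}$ does not depend on $s\in\T$, each $Y_t$ is centered, and $\sup_{t\in(0,1]\cap\T}\E[Y_t^2]<\infty$.
\end{ass}
\begin{ass}
$\E[|Y_1|^3]<\infty$, and $\sum_{g\ge0}(g+1)\theta(g)<\infty$ for one of the two choices
\[
\theta(g):=\int_0^{\alpha(g)}(1+Q(u))^3\,du\qquad\text{or}\qquad
\theta(g):=\rho(g)^{2/3}\,\E\big[(1+|Y_1|)^3\big].
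\]
\end{ass}
\begin{ass}
$\sigma^2:=\E[\xi_1^2]+2\sum_{j>1}\E[\xi_1\xi_j]$ is positive.
\end{ass}

Under (AS1-AS3), we prove:
{\it
\begin{enumerate}[(a)]
\item the Berry-Esseen theorem with rate $t^{-1/2}$ (Theorem~\ref{BE});
\item the first-order Edgeworth expansion with a uniform remainder $o(t^{-1/2})$, under a nonlattice condition (Theorem~\ref{Edg}).
\end{enumerate}}

The proofs consist in estimating $\varphi_t(\zeta):=\E[e^{i\zeta Y_t}]$. The difficulty lies in the frequencies $\zeta$ of constant order, which in the Markov case are controlled by a Fourier operator. Three arguments replace this operator.
\begin{itemize}
\item A gap of length $g$ is opened in $e^{i\zeta Y_t}$ by multiplying it by an average over $j$ of $e^{-i\zeta Y_{j,j+g}}$, which is nearly constant. Averaging over the position of a deleted block already occurs in Tikhomirov's method.
\item A recursion on scales shows that the mean square of $\varphi_k(\zeta)$ over $k<K$ decays almost like $1/(K\zeta^2)$.
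\item By stationarity, $\varphi_t(\zeta)$ is the expectation of an average of $e^{i\zeta Y_{k,k+t}}$ over $k$, as in van der Corput's inequality. These averages are small in $\L^2$, and are nearly orthogonal for distinct frequencies. This bounds the integral of $|\varphi_t|$ much better than any of our pointwise estimates.
\end{itemize}

Section~\ref{S2} discusses (AS2). The estimates of $\varphi_t$ are in Section~\ref{S3}, and the limit theorems in Section~\ref{S4}, where they are compared with earlier results. Section~\ref{S5} applies them to MAPs. The appendix shows that (a) fails if one only assumes $\alpha(g)=O(g^{-2})$, and that it fails for non-stationary arrays.

\section{The mixing condition (AS2)}\label{S2}

\subsection{Basic facts}

In both cases of (AS2) we have $\alpha(g)\le\theta(g)$. Set
\[
M:=\sup_{t\in(0,1]\cap\T}\E[Y_t^2]+\E[|Y_1|^3]+\sum_{g\ge0}(g+1)\theta(g).
\]
Since $\alpha$ is non-increasing,
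\begin{equation}\label{alpha}
\alpha(g)\le 2M(g+1)^{-2}\qquad\text{and}\qquad\alpha(g)=o(g^{-2}).
\end{equation}
For complex variables we write $\Cov(U,V):=\E[UV]-\E[U]\E[V]$.

\begin{lem}\label{cov}
Let $U$ be $\cF_0^a$-measurable and $V$ be $\cF_{a+g}^\infty$-measurable.
\begin{enumerate}[(i)]
\item If $|U|,|V|\le1$, then $|\Cov(U,V)|\le16\,\alpha(g)$.
\item If, for some $j,k,l$, one of $|U|,|V|$ is at most $1+|\xi_j|$ and the other is at most $(1+|\xi_k|)(1+|\xi_l|)$, then $|\Cov(U,V)|\le16\,\theta(g)$.
\end{enumerate}
\end{lem}
\begin{proof}
It suffices to get the constant $4$ for real variables. Rio's inequality \cite{Rio93} states that $|\Cov(U,V)|\le2\int_0^{2\alpha(g)}Q_UQ_V$, where $Q_U,Q_V$ are the quantile functions of $|U|,|V|$. This gives (i). It gives (ii) for the first choice of $\theta$, because $Q_U(u)Q_V(u)\le(1+Q(u/2))^3$. For the second choice, the operator $V\mapsto\E[V\mid\cF_0^a]-\E[V]$, acting on $\cF_{a+g}^\infty$-measurable variables, has norm at most $\rho(g)$ in $\L^2$ and at most $2$ in $\L^1$ and $\L^\infty$. By the Riesz-Thorin theorem its norm in $\L^3$ and $\L^{3/2}$ is at most $2\rho(g)^{2/3}$. H\"older's inequality concludes.
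\end{proof}

By (ii), the series in (AS3) converges absolutely and $\E[Y_t^2]\le C(1+t)$, with $C$ depending only on $M$. By (i), if $U_1,\dots,U_r$ are bounded by $1$ and depend on the increments in successive intervals at distance at least $g$ from each other, then
\begin{equation}\label{prod}
\big|\E[U_1\cdots U_r]-\E[U_1]\cdots\E[U_r]\big|\le16(r-1)\alpha(g).
\end{equation}

Let $\cP(a,b)$ be the set of finite convex combinations of products $UV$, where $U$ is $\cF_0^a$-measurable, $V$ is $\cF_b^\infty$-measurable and $|U|,|V|\le1$. This set is stable under products and conjugation. Applying (\ref{prod}) to $UFV$ and to $UV$, we get, for every $\cF_{a+g}^{b-g}$-measurable $F$ with $|F|\le1$,
\begin{equation}\label{three}
\forall\,\Theta\in\cP(a,b),\qquad|\Cov(\Theta,F)|\le48\,\alpha(g).
\end{equation}

\subsection{Sufficient conditions}\label{suff}

Let $n(u):=\#\{g:\alpha(g)>u\}$. With the first choice of $\theta$, the series in (AS2) is at most $\int_0^1n(u)^2(1+Q(u))^3du$. Hence (AS2) holds in each of the following cases:
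\begin{enumerate}
\item $Y_1$ is bounded and $\sum_g g\,\alpha(g)<\infty$;
\item $\E[|Y_1|^p]<\infty$ for some $p>3$ and $\sum_g g^{(p+3)/(p-3)}\alpha(g)<\infty$ (use H\"older's inequality);
\item $\E[|Y_1|^3\log^2(2+|Y_1|)]<\infty$ and $\alpha$ decays exponentially (split the integral according to whether $Q(u)\le u^{-1/4}$).
\end{enumerate}
With the second choice, (AS2) holds as soon as $\E[|Y_1|^3]<\infty$ and $\rho(g)=O(g^{-3-\varepsilon})$ for some $\varepsilon>0$.

\section{Estimates of the characteristic function}\label{S3}

In this section (AS1-AS3) hold and $\sigma=1$. Unless otherwise stated, the constants $C$, $\zeta_0$, $\zeta_1$ depend only on an upper bound for $M$. The value of $C$ may change from line to line.

\subsection{Expansions near the origin}

By Lemma~\ref{cov}(ii), the following series converge absolutely:
\begin{equation}\label{mu3}
\mu_3:=\E[\xi_1^3]+3\sum_{j>1}\E[\xi_1^2\xi_j+\xi_1\xi_j^2]+6\sum_{1<j<l}\E[\xi_1\xi_j\xi_l].
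\end{equation}

\begin{pro}\label{low}
For all $t\in\T$ and $\zeta\in\R$,
\begin{align}
|\varphi_t(\zeta)-e^{-t\zeta^2/2}|&\le C|\zeta|,\label{low1}\\
|\varphi_t(\zeta)-e^{-t\zeta^2/2}|&\le C\big(|\zeta|e^{-t\zeta^2/6}+|\zeta|^{4/3}\big).\label{low2}
\end{align}
Moreover, for each fixed $u\in\R$, as $t\to+\infty$,
\begin{equation}\label{low3}
\varphi_t(u/\sqrt t)=e^{-u^2/2}\Big(1+\frac{\mu_3(iu)^3}{6\sqrt t}\Big)+o(t^{-1/2}).
\end{equation}
\end{pro}

Inequality (\ref{low1}) is a weak form of the $W_1$ bound of \cite{DR}. We give a direct proof by telescoping, which covers both cases of (AS2).

\begin{proof}
We may assume $0<|\zeta|\le1$.

\emph{Proof of (\ref{low1}).} Fix an integer $n\ge1$. Set $\eta_j:=e^{i\zeta\xi_j}-1$, $\eta_1^\circ:=\eta_1-\E[\eta_1]$ and $G_j:=e^{i\zeta Y_{j,n}}$. We have $\varphi_n-\varphi_{n-1}=\E[\eta_1G_1]$ and $G_j=1+\sum_{j<l\le n}\eta_lG_l$. Using the last identity twice, we obtain
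\begin{equation}\label{tele}
\begin{split}
\varphi_n-\varphi_{n-1}=\E[\eta_1]\varphi_{n-1}&+\sum_{1<j\le n}\Cov(\eta_1,\eta_j)\varphi_{n-j}\\
&+\sum_{1<j<l\le n}\Cov(\eta_1^\circ\eta_j,\eta_lG_l).
\end{split}
\end{equation}
Since $|\eta_j|\le|\zeta\xi_j|$ and $|\eta_j-i\zeta\xi_j|\le\zeta^2\xi_j^2$, Lemma~\ref{cov}(ii) gives
\begin{align}
\big|\Cov(\eta_1,\eta_j)+\zeta^2\E[\xi_1\xi_j]\big|&\le C|\zeta|^3\theta(j-2),\label{dom1}\\
\big|\Cov(\eta_1^\circ\eta_j,\eta_lG_l)\big|&\le C|\zeta|^3\min\{\theta(j-2),\theta(l-j-1)\}.\label{dom2}
\end{align}
To get $\theta(j-2)$ in (\ref{dom2}), write the covariance as $\Cov(\eta_1,\eta_j\eta_lG_l)-\Cov(\eta_1,\eta_j)\E[\eta_lG_l]$. The minimum in (\ref{dom2}) has sum at most $2M$ over $(j,l)$. It follows first that $|\varphi_n-\varphi_{n-1}|\le C\zeta^2$ for all $n$. Hence replacing $\varphi_{n-j}$ by $\varphi_{n-1}$ in (\ref{tele}) costs at most $C\zeta^4\sum_j(j-1)\theta(j-2)\le C\zeta^4$. Therefore
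\begin{equation}\label{rec}
\varphi_n=(1-\zeta^2/2)\varphi_{n-1}+\zeta^2r_n\varphi_{n-1}+\zeta^3e_n(\zeta),\qquad|e_n(\zeta)|\le C,
\end{equation}
where $r_n:=\sum_{j>n}\E[\xi_1\xi_j]$ satisfies $\sum_n|r_n|\le C$. We iterate, and use $|(1-\zeta^2/2)^N-e^{-N\zeta^2/2}|\le C\zeta^2$:
\begin{equation}\label{iter}
\Big|\varphi_N(\zeta)-e^{-N\zeta^2/2}-\zeta^3\sum_{n=1}^N(1-\zeta^2/2)^{N-n}e_n(\zeta)\Big|\le C\zeta^2 .
\end{equation}
This proves (\ref{low1}) at integer times, and $|\varphi_t-\varphi_{\lfloor t\rfloor}|\le C|\zeta|$ gives the general case.

\emph{Proof of (\ref{low2}).} By (\ref{low1}) we may assume $t\zeta^2\ge100$. Then $g:=\lceil|\zeta|^{-2/3}\rceil\le t/6$. Let $Z$ be the average of $e^{-i\zeta Y_{j,j+g}}$ over the integers $j\in[t/3,t/2]$. The corresponding average of $Y_{j,j+g}$ is a sum of $g$ averages of consecutive $\xi_k$, so its $\L^2$-norm is at most $Cg/\sqrt t\le Cg|\zeta|$. By Taylor's formula, $\E|Z-1|\le Cg\zeta^2$. Next, by Lemma~\ref{cov}(i), $\E[e^{i\zeta Y_t}Z]$ is within $16\alpha(g)$ of the average of $\varphi_j\varphi_{t-j-g}$. Both indices are at least $t/3$, so (\ref{low1}) gives
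\[
|\varphi_j\varphi_{t-j-g}-e^{-t\zeta^2/2}|\le C\big(|\zeta|e^{-t\zeta^2/6}+g\zeta^2\big).
\]
Finally, $g\zeta^2+\alpha(g)\le C|\zeta|^{4/3}$.

\emph{Proof of (\ref{low3}).} For fixed $l$, and uniformly over any uniformly integrable family of $\cF_0^l$-measurable variables $F$, we have
\begin{equation}\label{dec}
\lim_{\zeta\to0}\ \sup_{s\ge l}\big|\E[Fe^{i\zeta Y_{l,s}}]-\E[F]\varphi_s(\zeta)\big|=0.
\end{equation}
Indeed, truncation reduces this to $|F|\le1$. Replacing $Y_{l,s}$ and $Y_s$ by $Y_{\min(l+g,s),s}$ then bounds the difference by $C|\zeta|\sqrt{1+l+g}+16\alpha(g)$, for every $g$.

As $\zeta\to0$, the variable $(i\zeta)^{-3}(\eta_1^\circ\eta_j-\E[\eta_1^\circ\eta_j])\eta_l$ converges in $\L^1$ to a variable with mean $\E[\xi_1\xi_j\xi_l]$. By (\ref{dec}), the covariance in (\ref{dom2}) is thus $(i\zeta)^3(\E[\xi_1\xi_j\xi_l]\varphi_{n-1}+o(1))$, uniformly in $n\ge l$. The coefficients of $(i\zeta)^3$ in the Taylor expansions of $\E[\eta_1]$ and $\Cov(\eta_1,\eta_j)$ are $\E[\xi_1^3]/6$ and $\E[\xi_1^2\xi_j+\xi_1\xi_j^2]/2$. The dominations (\ref{dom1})-(\ref{dom2}) now give
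\[
e_n(\zeta)-i^3\mu_3\,\varphi_{n-1}(\zeta)/6\longrightarrow0\qquad\text{as }(n,\zeta)\to(+\infty,0).
\]
Take $\zeta=u/\sqrt t$ and $N=\lfloor t\rfloor$. By (\ref{low1}), $(1-\zeta^2/2)^{N-n}\varphi_{n-1}(\zeta)\to e^{-u^2/2}$ uniformly in $n\le N$. So (\ref{iter}) gives the expansion (\ref{low3}) for $\varphi_N(\zeta)$. Finally, with $v:=t-N$,
\[
\varphi_t(\zeta)-\varphi_N(\zeta)=\E[(e^{i\zeta Y_v}-1)e^{i\zeta Y_{v,t}}]=i\zeta\,\E[Y_ve^{i\zeta Y_{1,t}}]+O(\zeta^2),
\]
which is $o(\zeta)$ by (\ref{dec}) and (AS1).
\end{proof}

\subsection{Opening gaps}

By (\ref{low1}), there is $\zeta_0\in(0,1]$ such that $|\varphi_{\lceil\zeta^{-2}\rceil}(\zeta)|\ge1/2$ for $0<|\zeta|\le\zeta_0$. For these $\zeta$, set $\omega(\zeta):=\alpha(\lceil\zeta^{-2}\rceil)+|\zeta|^5$. By (\ref{alpha}),
\begin{equation}\label{omega}
\omega(\zeta)\le C\zeta^4,\qquad\omega(\zeta)=o(\zeta^4)\quad(\zeta\to0).
\end{equation}

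\begin{lem}\label{gap}
Let $a\in\N$, $N\in\T$ and $b:=a+N$. Let $\Theta,\Theta^*\in\cP(a,b)$ satisfy $|\Theta|\le\Theta^*$. Then, for $0<|\zeta|\le\zeta_0$,
\[
\big|\E[\Theta\,e^{i\zeta Y_{a,b}}]\big|\le C\,\frac{\E[\Theta^*]}{(1+N\zeta^2)^3}+C\omega(\zeta).
\]
In particular,
\begin{equation}\label{point}
|\varphi_t(\zeta)|\le C(1+t\zeta^2)^{-3}+C\omega(\zeta).
\end{equation}
\end{lem}
\begin{proof}
Set $g:=\lceil\zeta^{-2}\rceil$ and $L:=\lfloor N/73\rfloor$. If $L<2g$, then $N\zeta^2\le C$ and the trivial bound $\E[\Theta^*]$ suffices. Assume $L\ge2g$. The intervals $I_r:=[a+(2r-1)L,\,a+2rL]$, $1\le r\le36$, are at distance at least $L$ from each other and from $a$ and $b$. Let $Z_r$ be the average of
\[
e^{-i\zeta Y_{j,j+g}}/\varphi_g(-\zeta)
\]
over the integers $j$ with $[j,j+g]\subset I_r$. Then $|Z_r|\le2$ and $\E[Z_r]=1$. By Lemma~\ref{cov}(i) and the summability of $\alpha$,
\[
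\E\big[|1-Z_r|^2\big]\le Cg/L\le C(1+N\zeta^2)^{-1}.
\]
Define
\[
D_p:=\prod_{r=6p-5}^{6p}(1-Z_r)\quad(1\le p\le6),\qquad H:=\prod_{p=1}^6(1-D_p).
\]
We have $|1-H|\le C\sum_p|D_p|$, and $\E|D_p|\le C(1+N\zeta^2)^{-3}+C\alpha(g)$ by (\ref{prod}). Thus, by (\ref{three}),
\[
\big|\E[\Theta e^{i\zeta Y_{a,b}}(1-H)]\big|\le C\sum_p\E[\Theta^*|D_p|]\le C\,\frac{\E[\Theta^*]}{(1+N\zeta^2)^3}+C\alpha(g).
\]

Each $1-D_p$ is a signed sum of nonempty products of distinct $Z_r$. Hence $e^{i\zeta Y_{a,b}}H$ is a linear combination, with coefficients of total modulus at most $C$, of variables
\[
\exp\Big(i\zeta Y_{a,b}-i\zeta\sum_{k=1}^dY_{j_k,j_k+g}\Big),\qquad6\le d\le36,
\]
where $j_1<\dots<j_d$ and the gaps $[j_k,j_k+g]$ lie in distinct intervals $I_r$. The product of such a variable with $\Theta$ equals $\Theta'F$, where
\[
\Theta':=\Theta\,e^{i\zeta Y_{a,j_1}}e^{i\zeta Y_{j_d+g,b}}\in\cP(j_1,j_d+g),\qquad F:=\prod_{k=1}^{d-1}e^{i\zeta Y_{j_k+g,\,j_{k+1}}}.
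\]
The variable $F$ involves at least five intervals of length at least $L$. By (\ref{three}), (\ref{prod}) and (\ref{low1}),
\[
|\E[\Theta'F]|\le\E[\Theta^*]\,|\E[F]|+48\alpha(g)\le\E[\Theta^*]\big(e^{-L\zeta^2/2}+C|\zeta|\big)^5+C\alpha(g).
\]
Since $L\ge N/146$ and $\E[\Theta^*]\le1$, the lemma follows.
\end{proof}

\subsection{Decay in mean square}

The term $\omega(\zeta)$ in (\ref{point}) does not decrease with time. We now remove it on average. For $K\ge1$, set
\[
m_K(\zeta):=\frac1{K^2}\sum_{0\le k,l<K}|\varphi_{|k-l|}(\zeta)|^2.
\]
For $N\in\N$, set
\[
A_N(\zeta):=\sup\big|\E[Ue^{i\zeta Y_{a,a+N}}V]\big|,
\]
where $a\in\N$, $U$ is a function of $(\xi_k)_{k\le a}$, $V$ is a function of $(\xi_k)_{k>a+N}$, and $|U|,|V|\le1$. This quantity is non-increasing in $N$. It is continuous in $\zeta$, since $|A_N(\zeta)-A_N(\zeta')|\le|\zeta-\zeta'|\,\E|Y_N|$.

\begin{lem}\label{scales}
There is an absolute constant $\varepsilon_0>0$ with the following property. If $N\ge1$ and $A_N(\zeta)\le\varepsilon_0$, then $m_K(\zeta)\le C(N/K)^{49/50}$ for all $K\ge1$.
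\end{lem}
\begin{proof}
Let $q:=7^{100}$ and $\varepsilon_0:=(3q^2)^{-3}$. For $p=2,4$, define
\[
x_p(K):=\sup\Big\|\frac1K\sum_{0\le k<K}c_ke^{i\zeta Y_k}\Big\|_p,
\]
the supremum being over complex numbers $|c_k|\le1$. If $Y'$ is an independent copy of $Y$, then $m_K(\zeta)=\E\big[|K^{-1}\sum_{k<K}e^{i\zeta(Y_k-Y'_k)}|^2\big]$. Conditioning on $Y'$ gives $m_K(\zeta)\le x_2(K)^2$.

Let $K\ge N$, and write $x_p$ for $x_p(K)$. An average of length $qK$ has the form
\[
Z=\frac1q\sum_{0\le j<q}e^{i\zeta Y_{jK}}Z_j,\qquad Z_j:=\frac1K\sum_{0\le k<K}c_{jK+k}\,e^{i\zeta Y_{jK,jK+k}},
\]
with $|Z_j|\le1$ and $\|Z_j\|_p\le x_p$.

In the expansion of $q^2\E[|Z|^2]$, at most $3q$ pairs $(j,l)$ satisfy $|j-l|\le1$, and each contributes at most $x_2^2$. For $l\ge j+2$, the term is $\E[Ue^{i\zeta Y_{(j+1)K,lK}}V]$ with $U:=\overline{Z_j}e^{i\zeta Y_{jK,(j+1)K}}$ and $V:=Z_l$. Truncating $U$ and $V$ at the level $sx_4$ changes each of them by at most $x_4/s$ in $\L^2$. So this term has modulus at most $(\varepsilon_0s^2+2/s)x_4^2$, which equals $q^{-2}x_4^2$ for $s=3q^2$. Thus
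\begin{equation}\label{x2}
x_2(qK)\le\sqrt3\,q^{-1/2}x_2+q^{-1}x_4.
\end{equation}

Next, $|Z|\le x_2+q^{-1}|\sum_jR_j|$, where $R_j:=|Z_j|-\E|Z_j|$ is centered, $|R_j|\le1$ and $\|R_j\|_4\le2x_4$. Consider the sum of the $R_j$ over the indices of a given parity. Expand its fourth power and apply (\ref{prod}) to each monomial. This bounds its fourth moment by $3q^2(2x_4)^4+48q^4\alpha(K)$. Thus
\begin{equation}\label{x4}
x_4(qK)\le x_2+6q^{-1/2}x_4+6\alpha(K)^{1/4}.
\end{equation}

Set $y(K):=\sqrt K\,\big(x_2(K)+q^{-1/2}x_4(K)\big)$. By (\ref{x2}), (\ref{x4}) and (\ref{alpha}), we have $y(qK)\le7y(K)+C$ for $K\ge N$. As $y(N)\le2\sqrt N$, we get $y(q^jN)\le C7^j\sqrt N$, so that $x_2(q^jN)\le Cq^{-49j/100}$. Finally, $Kx_2(K)$ is non-decreasing, because coefficients may be set to $0$. Hence $x_2(K)\le C(N/K)^{49/100}$ for all $K\ge N$. The case $K<N$ is trivial.
\end{proof}

Frequencies far from the origin require the following condition. If $u$ is a measurable function of $(\xi_k)_{k\ge1}$, then $u\circ\tau$ denotes the same function of $(\xi_{k+1})_{k\ge1}$.

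\medskip
\noindent\textbf{Nonlattice condition.} {\it For $\zeta\ne0$ and $\lambda\in\mathbb C$, the equation $e^{i\zeta\xi_1}\,u\circ\tau=\lambda u$ a.s.\ has no solution $u$ with $|u|=1$.}

\begin{lem}\label{NL}
Under the nonlattice condition, $A_N\to0$ uniformly on compact subsets of $\R\setminus\{0\}$.
\end{lem}
\begin{proof}
By Dini's theorem, it suffices to consider a fixed $\zeta\ne0$. As in the Wold decomposition of an isometry, introduce the decreasing closed subspaces $\cE_n:=e^{i\zeta Y_n}\,\L^2(\sigma(\xi_k,k>n))$, with orthogonal projections $p_n$. If $u,u'\in\bigcap_n\cE_n$, then $u'\overline u$ is tail measurable, hence constant by mixing. A nonzero $u$ in this intersection can therefore be normalized so that $|u|=1$. Taking $u':=e^{i\zeta\xi_1}u\circ\tau$, which is also in the intersection, then contradicts the nonlattice condition. So the intersection is $\{0\}$, and $p_n\to0$ strongly.

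Let $G:=U_0e^{i\zeta Y_{c,c+g}}V_0$ and $G':=Ue^{i\zeta Y_{a,a+N}}V$ be as in the definitions of $A_g$ and $A_N$. Set $F:=e^{i\zeta Y_{c+g}}V_0$. Let $0\le j<J$ and $N\ge J+c+g$. In the product $G'\cdot\overline G\circ\tau^{a+j}$, the $g$ increments following time $a+j+c$ cancel. The factor to the left of this gap is bounded by $1$. The factor to its right is $(\overline Fv)\circ\tau^{a+j}$ for some $v\in\cE_{N-j}$ with $|v|\le1$. Hence
\[
\big|\E[G'\cdot\overline G\circ\tau^{a+j}]\big|\le\|p_{N-J}F\|_2+16\alpha(g).
\]
Averaging over $j$ and taking the supremum over $G'$, we obtain
\[
|\E[G]|\,A_N(\zeta)\le\Big\|\frac1J\sum_{0\le j<J}G\circ\tau^j-\E[G]\Big\|_1+\|p_{N-J}F\|_2+16\alpha(g).
\]
Let $N\to+\infty$, then $J\to+\infty$ using the ergodic theorem, and take the supremum over $G$. With $A_\infty:=\lim_NA_N(\zeta)$, this gives $A_\infty^2\le A_g(\zeta)A_\infty\le16\alpha(g)$ for every $g$. So $A_\infty=0$.
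\end{proof}

\begin{pro}\label{mean}
There is $\zeta_1\in(0,\zeta_0]$ such that, for $K\ge1$ and $0<\zeta\le\zeta_1$,
\[
m_K(\zeta)\le C\Big(\frac1{K\zeta^2}+K^{-7/9}\Big).
\]
Under the nonlattice condition, this holds on every interval $(0,\Lambda]$, with a constant depending on $\Lambda$ and on the law of the process.
\end{pro}
\begin{proof}
By Lemma~\ref{gap} with $\Theta=UV$ and $\Theta^*=1$, we can choose $\zeta_1$ and $C_1$ so that $A_N(\zeta)\le\varepsilon_0$ for $0<\zeta\le\zeta_1$ and $N=\lceil C_1\zeta^{-2}\rceil$. If $\zeta\ge K^{-1/10}$, then $N/K\le CK^{-4/5}$, and Lemma~\ref{scales} gives the result since $\frac45\cdot\frac{49}{50}>\frac79$. If $\zeta<K^{-1/10}$, then by (\ref{point}),
\[
m_K(\zeta)\le\frac2K\sum_{0\le k<K}|\varphi_k(\zeta)|^2\le\frac C{K\zeta^2}+C\zeta^8,\qquad\text{with }\zeta^8\le K^{-4/5}.
\]
On $[\zeta_1,\Lambda]$, Lemma~\ref{NL} allows us to apply Lemma~\ref{scales} with a single $N$.
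\end{proof}

\subsection{Integration over the frequencies}

\begin{pro}\label{vdc}
Let $t\ge2$ and $K:=\lfloor t/2\rfloor$. Let $I$ be an interval of length $\ell\in(0,\zeta_0]$, and let $m\ge t^{-2}$ be an upper bound for $m_K$ on $I$. Then
\[
\frac1\ell\int_I|\varphi_t(\zeta)|\,d\zeta\le C\Big(\frac m{\ell\sqrt t}+\ell^4\Big)^{1/2}.
\]
\end{pro}
\begin{proof}
Define
\[
W(\zeta):=\frac1K\sum_{0\le k<K}e^{i\zeta Y_{k,k+t}},\qquad
\Theta_\zeta:=\frac1K\sum_{0\le k<K}e^{i\zeta Y_{k,K}}e^{i\zeta Y_{t,t+k}}.
\]
Then $\E[W(\zeta)]=\varphi_t(\zeta)$ by stationarity, $W(\zeta)=\Theta_\zeta\,e^{i\zeta Y_{K,t}}$, and $\Theta_\zeta\in\cP(K,t)$. For $k\le l<K$ we have $Y_{k,k+t}-Y_{l,l+t}=Y_{k,l}-Y_{t+k,t+l}$, and the last two increments are separated by a gap of length at least $K$. Therefore
\[
\E\big[|\Theta_\zeta|^2\big]=\E\big[|W(\zeta)|^2\big]\le m_K(\zeta)+16\alpha(K)\le Cm\qquad(\zeta\in I).
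\]
For distinct $\zeta,\zeta'\in I$, apply Lemma~\ref{gap} on $[K,t]$ at the small frequency $\zeta-\zeta'$, with
\[
\Theta:=\Theta_\zeta\overline{\Theta_{\zeta'}},\qquad\Theta^*:=\big(|\Theta_\zeta|^2+|\Theta_{\zeta'}|^2\big)/2.
\]
Both belong to $\cP(K,t)$, and $t-K\ge t/2$. We get
\[
\big|\E[W(\zeta)\overline{W(\zeta')}]\big|\le\frac{Cm}{(1+t(\zeta-\zeta')^2)^3}+C\ell^4.
\]
Let $w$ be a measurable function with $|w|=1$ and $w\varphi_t=|\varphi_t|$. By the Cauchy-Schwarz inequality,
\begin{align*}
\Big(\int_I|\varphi_t|\Big)^2&=\Big|\E\int_IwW\Big|^2\le\E\Big[\Big|\int_IwW\Big|^2\Big]\\
&\le\int_I\int_I\big|\E[W(\zeta)\overline{W(\zeta')}]\big|\,d\zeta\,d\zeta'\le C\Big(\frac{m\ell}{\sqrt t}+\ell^6\Big).\qedhere
\end{align*}
\end{proof}

\begin{cor}\label{high}
Set $J_t(\Lambda):=\int_{t^{-2/5}}^\Lambda|\varphi_t(\zeta)|\,d\zeta/\zeta$. Then $J_t(\zeta_1)\le Ct^{-1/2}$ for $t\ge C$. Under the nonlattice condition, $J_t(\Lambda)=o(t^{-1/2})$ for every $\Lambda>0$.
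\end{cor}
\begin{proof}
In the first case, take $\Lambda=\zeta_1$ and $\kappa=1$. In the second case, fix any $\kappa\ge1$; the constants may then depend on $\Lambda$ and on the law, but not on $\kappa$. For large $t$, (\ref{point}) gives
\begin{equation}\label{mid}
\int_{t^{-2/5}}^{2\kappa t^{-1/8}}|\varphi_t(\zeta)|\,\frac{d\zeta}\zeta\le Ct^{-3/5}+C\int_0^{2\kappa t^{-1/8}}\omega(\zeta)\,\frac{d\zeta}\zeta.
\end{equation}
By (\ref{omega}), this is at most $C\kappa^4t^{-1/2}$, and it is $o(t^{-1/2})$ for fixed $\kappa$.

The rest of the range is covered by the intervals $[s,2s]$ with $s=2^{-j}\Lambda\ge\kappa t^{-1/8}$, $j\ge1$. For such an $s$, set
\[
m:=\frac1{ts^2}+t^{-7/9}\le2t^{-3/4},\qquad\ell:=(m/\sqrt t)^{1/5}\le2t^{-1/4}.
\]
By Proposition~\ref{mean}, $m_{\lfloor t/2\rfloor}\le Cm$ on $[s,2s]$. For large $t$ we have $\ell\le\min(s,\zeta_0)$, so $[s,2s]$ splits into intervals with lengths in $[\ell/2,\ell]$. Proposition~\ref{vdc} on each of them yields
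\[
\int_s^{2s}|\varphi_t(\zeta)|\,\frac{d\zeta}\zeta\le C\ell^2\le C\big(t^{-3/5}s^{-4/5}+t^{-23/45}\big).
\]
The sum over $s$ is at most $C(\kappa^{-4/5}t^{-1/2}+t^{-23/45}\log t)$, and $23/45>1/2$. With (\ref{mid}), this proves the first assertion. In the second case it shows that $\limsup_t\sqrt t\,J_t(\Lambda)\le C\kappa^{-4/5}$ for every $\kappa\ge1$.
\end{proof}

\section{Refinements of the central limit theorem}\label{S4}

Let $\Phi$ be the standard Gaussian distribution function. We use Esseen's smoothing inequality \cite[XVI.3]{Fel} in the following form. Let $F$ be the distribution function of a centered law. Let $G$ be $\Phi$, or the Edgeworth approximation of Theorem~\ref{Edg}. If $\widehat F,\widehat G$ are their Fourier-Stieltjes transforms, then for every $R>0$,
\begin{equation}\label{smooth}
\sup|F-G|\le\frac2\pi\int_0^R|\widehat F(u)-\widehat G(u)|\,\frac{du}u+\frac{24\sup|G'|}{\pi R}.
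\end{equation}

\subsection{The Berry-Esseen theorem}

\begin{thm}\label{BE}
Under (AS1-AS3), there is a constant $B$ such that, for all $t\in\T\setminus\{0\}$,
\[
\Delta_t:=\sup_{x\in\R}\Big|\P\Big\{\frac{Y_t}{\sigma\sqrt t}\le x\Big\}-\Phi(x)\Big|\le\frac B{\sqrt t}.
\]
The constant $B$ depends only on an upper bound for $M$ and a positive lower bound for $\sigma$.
\end{thm}
\begin{proof}
Dividing $Y$ by $\sigma$ multiplies $M$ by at most $\max(1,\sigma^{-3})$, so we may assume $\sigma=1$. Since $\Delta_t\le1$, we may also assume $t\ge C$. Apply (\ref{smooth}) with $R=\zeta_1\sqrt t$, and set $u=\zeta\sqrt t$. By (\ref{low2}),
\[
\int_0^{t^{-2/5}}|\varphi_t(\zeta)-e^{-t\zeta^2/2}|\,\frac{d\zeta}\zeta\le C\big(t^{-1/2}+t^{-8/15}\big).
\]
On $[t^{-2/5},\zeta_1]$, the contribution of $\varphi_t$ is at most $Ct^{-1/2}$ by Corollary~\ref{high}, and that of $e^{-t\zeta^2/2}$ is at most $Ct^{-3/5}$.
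\end{proof}

\begin{rem}
Cases 1 and 2 of Subsection~\ref{suff} are the conditions of Bolthausen \cite{Bol}, whose theorem thus extends from Harris recurrent Markov chains to all stationary sequences. Since $\alpha\le\phi$, case 1 contains Rio's bound \cite{Rio96} for bounded sequences with $\sum_gg\,\phi(g)<\infty$. Case 3 removes the factor $\log^2n$ from the bound of \cite{Tik}, under a moment condition that is stronger only by a logarithmic factor. For exponentially $\rho$-mixing sequences, the third moment is enough. The quantile condition in (AS2) is the one used in \cite{DR} for the distance $W_1$.
\end{rem}

\subsection{The first-order Edgeworth expansion}

\begin{thm}\label{Edg}
Assume (AS1-AS3) and the nonlattice condition. Then, with $\mu_3$ given by (\ref{mu3}) and uniformly in $x\in\R$,
\[
\P\Big\{\frac{Y_t}{\sigma\sqrt t}\le x\Big\}=\Phi(x)+\frac{\mu_3}{6\sigma^3\sqrt t}(1-x^2)\Phi'(x)+o\Big(\frac1{\sqrt t}\Big).
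\]
\end{thm}
\begin{proof}
Assume $\sigma=1$. Let $G_t$ be the sum of the first two terms on the right. Then $\widehat G_t$ is the main term of (\ref{low3}), and $\sup|G_t'|\le C$ for $t\ge1$. For $u>0$, set
\[
d_t(u):=\sqrt t\,|\varphi_t(u/\sqrt t)-\widehat G_t(u)|/u.
\]
By (\ref{low3}), $d_t\to0$ pointwise. By (\ref{low2}),
\[
d_t(u)\le\min\big\{d_t(u),Ce^{-u^2/6}\big\}+Cu^{1/3}t^{-1/6}.
\]
Integrate over $[0,t^{1/10}]$. The first term gives $o(1)$ by dominated convergence, and the second gives $O(t^{-1/30})$. For fixed $\Lambda$, the integral of $d_t$ over $[t^{1/10},\Lambda\sqrt t]$ tends to $0$ by Corollary~\ref{high} and the Gaussian decay of $\widehat G_t$. Hence (\ref{smooth}) with $R=\Lambda\sqrt t$ gives
\[
\limsup_{t\to+\infty}\sqrt t\,\sup_x\big|\P\{Y_t\le x\sqrt t\}-G_t(x)\big|\le C/\Lambda,
\]
with $C$ independent of $\Lambda$. Let $\Lambda\to+\infty$.
\end{proof}

\begin{rem}
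Taking differences yields a local limit theorem: for fixed $h>0$ and uniformly in $x\in\R$,
\[
\sigma\sqrt t\;\P\{x<Y_t\le x+h\}-h\,\Phi'\big(x/(\sigma\sqrt t)\big)\longrightarrow0.
\]
G\"otze and Hipp \cite{GH} obtain expansions of higher order for weakly dependent sequences. They assume exponential mixing, an approximate Markov property and a conditional Cram\'er condition. None of these is needed in Theorem~\ref{Edg}.
\end{rem}

\section{Markov additive processes with an $\L^2$-spectral gap}\label{S5}

Let $(X_t,Y_t)_{t\in\T}$ be a MAP on $\mathbb X\times\R$ as in \cite{FHL}, with natural filtration $(\cG_t)$. Given $\cG_s$, the process $(X_{s+t},Y_{s,s+t})_{t\in\T}$ has the law of the MAP started at $(X_s,0)$ \cite[Lem.~3.2]{FHL}. Let $(P_t)$ be the semigroup of $X$, let $\pi$ be its invariant probability, and set $\Pi f:=\pi(f)1_{\mathbb X}$. We take $X_0\sim\pi$ and $Y_0=0$. The Markov nonlattice condition of \cite{FHL} excludes any almost sure relation $Y_1+\beta(X_1)-\beta(X_0)\in a+h\Z$ with $a,h\in\R$ and $\beta$ bounded and measurable.

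\begin{thm}\label{MAP}
Assume that $\|P_t-\Pi\|_2\to0$, that $\E[Y_1]=0$ and $\sigma^2>0$, and that
\[
\E[|Y_1|^3]<\infty,\qquad\sup_{t\in(0,1]\cap\T}\E[Y_t^2]<\infty.
\]
Then the conclusion of Theorem~\ref{BE} holds. Under the Markov nonlattice condition, so does the conclusion of Theorem~\ref{Edg}.
\end{thm}
\begin{proof}
The increments are stationary. The function $t\mapsto\E[Y_t]$ is additive and locally bounded, so it equals $t\,\E[Y_1]=0$. This gives (AS1). For (AS2) we argue as in \cite[Prop.~3.1]{FHL}. If $V\in\L^2(\cF_{a+g}^\infty)$, then $\E[V\mid\cG_{a+g}]=v(X_{a+g})$ with $\|v\|_{\L^2(\pi)}\le\|V\|_2$, and
\[
\E[V\mid\cG_a]-\E[V]=\big((P_g-\Pi)v\big)(X_a).
\]
Thus $\rho(g)\le\|P_g-\Pi\|_2$. This norm is submultiplicative and tends to $0$, so it decays exponentially.

It remains to compare the two nonlattice conditions. Suppose that $e^{i\zeta\xi_1}u\circ\tau=\lambda u$ with $\zeta\ne0$ and $|u|=1$, so that $|\lambda|=1$. Let $w(x)$ be the expectation of $u$ for the MAP started at $(x,0)$. Since $u=\lambda^{-n}e^{i\zeta Y_n}u\circ\tau^n$, we have
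\[
\E[u\mid\cG_n]=\lambda^{-n}e^{i\zeta Y_n}w(X_n).
\]
This martingale converges to $u$ in $\L^2$ and has constant $\L^2$-norm, so it equals $u$ for every $n$. Taking $n=0$ and $n=1$ gives $|w|=1$ $\pi$-a.e.\ and $e^{i\zeta Y_1}w(X_1)=\lambda w(X_0)$. Writing $w=e^{i\zeta\beta}$ with $\beta$ bounded contradicts the Markov nonlattice condition.
\end{proof}

\begin{rem}
Theorems~4.2 to 4.4 of \cite{FHL} give these conclusions when $\sup_{t\in(0,1]\cap\T}\E[|Y_t|^{3+\varepsilon}]<\infty$. For $Y_n=\sum_{k\le n}f(X_k)$, the Berry-Esseen bound at the order $3$ is due to Herv\'e \cite{Her}. The independent case shows that this order cannot be lowered. By the last sentence of Theorem~\ref{BE}, the Berry-Esseen bound of \cite[Th.~5.1]{FHL}, which is uniform over a parametric family of MAPs, also holds when only the third absolute moments are uniformly bounded.
\end{rem}

\section{Conclusion}

For a real process with stationary increments, the Berry-Esseen theorem and the first-order Edgeworth expansion follow from mixing and moment conditions, together with a nonlattice condition for the expansion. For MAPs with an $\L^2$-spectral gap, the moment condition is that of the independent case. The appendix shows that the power $2$ in the strong mixing rate is critical. We do not claim that the $\rho$-mixing rate in (AS2) is optimal, and the constant $B$ produced by the proof is far too large for numerical use.

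\appendix
\section{Two examples on the sharpness of the assumptions}

\textbf{1)} \emph{There is a stationary sequence with all moments finite, $\sigma>0$ and $\alpha(g)=O(g^{-2})$, such that $\Delta_n\ge c\,n^{-1/2}\log n$ for some $c>0$ and all large $n$.}

Let $(N_I)$ be independent Poisson variables with means $|I|^{-4}$, indexed by the finite nonempty intervals $I$ of $\Z$. Set $\xi_k:=\sum_{I\ni k}(N_I-|I|^{-4})$. This is a centered Poisson variable, and $\sigma^2=\sum_{L\ge1}L^{-2}$. The two sides of a gap of length $g$ coincide with independent processes, unless some $I$ with $N_I>0$ meets both. Hence $\alpha(g)\le C\sum_{L>g}L^{-3}=O(g^{-2})$.

With $\ell_I:=|I\cap[1,n]|$, we have $\varphi_n=|\varphi_n|e^{-iB_n}$, where
\[
B_n(\zeta):=\sum_I|I|^{-4}\big(\zeta\ell_I-\sin(\zeta\ell_I)\big),\qquad|\varphi_n(\zeta)|\ge e^{-n\sigma^2\zeta^2/2}.
\]
For $x\ge0$ we have $0\le x-\sin x\le Cx^{5/2}$, and $\sum_{|I|=L}\ell_I=nL$. So $0\le B_n(\zeta)\le Cn\zeta^{5/2}$ for $\zeta\ge0$. In particular, $B_n(u/\sqrt n)\in[0,1]$ for $0\le u\le\log n$ and large $n$. For $u\in[1,2]$, the intervals $I\subset[1,n]$ with $|I|\le\sqrt n$ give $B_n(u/\sqrt n)\ge c\,n^{-1/2}\log n$. With $f(x):=\sqrt{\pi/2}\,xe^{-x^2/2}$, it follows that
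\[
\E[f(Y_n/\sqrt n)]=\int_0^\infty\mathrm{Im}\,\varphi_n(u/\sqrt n)\,ue^{-u^2/2}\,du\le-c\,\frac{\log n}{\sqrt n}+e^{-(\log n)^2/2}.
\]
Since $f$ is odd and of bounded variation, the left side has modulus at most $C\Delta_n$. This proves the claim.

\medskip
\noindent\textbf{2)} \emph{For non-stationary triangular arrays, no polynomial strong mixing rate implies the bound $O(n^{-1/2})$.}

Fix $\gamma\ge1$ and set $h:=n^{1/(8\gamma)}$. The odd integrable function $\psi(x):=\frac12\sin(3x)(\sin x/x)^2$ can be written as $\int_1^5k(v)\sin(vx)\,dv$, with $k\ge0$ and $\int k=1/2$. Let the $n$-th row have density $1+\psi((x_1+\dots+x_n)/h)$ with respect to the standard Gaussian law on $\R^n$, and let $S$ be its sum. The moments of the entries are bounded uniformly in $n$. Moreover $\E[S^2]=n$ and $\E[S]=O(ne^{-n/(2h^2)})$, so centering has a negligible effect.

The law of the row is within $Ch/\sqrt n$ of the Gaussian law in total variation. After $g$ coordinates are integrated out, its density is within $e^{-g/(2h^2)}$ of $1$. Distinguishing $g\le h^3$ from $g>h^3$, we get, uniformly in $n$,
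\[
\alpha(g)\le C\min\big\{h/\sqrt n,\ e^{-g/(2h^2)}\big\}\le C_\gamma(1+g)^{-\gamma}.
\]
On the other hand, $\int_0^\infty\psi=\int_1^5k(v)\,dv/v>0$, and
\[
\P\{S>0\}-\frac12\sim\frac h{\sqrt{2\pi n}}\int_0^\infty\psi(x)\,dx,
\]
which is not $O(n^{-1/2})$.

\end{document}
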